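\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cl}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\Ainf}{\mathrm{A}_{\mathrm{inf}}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
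\newcommand{\ett}{\textup{\'et}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{construction}[theorem]{Construction}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainlemma}[mainthm]{Lemma}
\newtheorem{mainrmk}[mainthm]{Remark}

\title[The crystalline torsion of a homotopy type]{The crystalline torsion of a homotopy type: \\ the case of surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homotopy type with no $p$-torsion in its cohomology can force torsion in the crystalline cohomology of every good reduction of every projective variety which realizes it. The torsion is bounded below in terms of a signature. We also determine the order of growth of crystalline torsion in the fiber powers of a family with generically immersive period map.
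\end{abstract}
\maketitle

\section{Introduction}

The $\Ainf$-cohomology of \cite{BMS} shows that the topology of a complex variety constrains its reductions: $p$-torsion in singular cohomology forces torsion in the crystalline cohomology of any good reduction at $p$. In this paper we find a second topological cause of crystalline torsion, namely the signature of a surface bundle. It acts at every prime, for every choice of complex structure and of smooth model, and it acts even when singular cohomology has no $p$-torsion at all. The same mechanism shows that the torsion inequality of \cite{BMS} is very far from an equality for familiar varieties, such as high fiber powers of the universal abelian scheme over a compact Shimura variety.

\subsection{Background}
Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $\mO_K$ and algebraically closed residue field $k$ of characteristic $p$. We always equip $K$ with an isomorphism $\cl K \cong \C$.\footnote{A variety over a finite extension of $\Q_p$, together with a complex embedding, can be brought into this setting by base change, without changing the complex variety.} For a smooth projective $\mO_K$-scheme $\fY$ with generic fiber $Y$, put
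$$\beta_{\dR}(\fY) = \sum_i \dim_k H^i_{\dR}(\fY_k), \qquad \beta_{\ett}(\fY) = \sum_i \dim_{\F_p} H^i(Y(\C), \F_p).$$
Let $C$ be the completion of $\cl K$. Modulo $p$, the $\Ainf$-cohomology of $\fY_{\mO_C}$ is a perfect complex over the valuation ring $\mO_C^\flat$. Its generic fiber computes \'etale cohomology and its special fiber computes de Rham cohomology (\cite[Theorem 1.8]{BMS}; see \cite{Yao} for another proof of the crystalline comparison). Hence
\begin{equation} \label{eq:BMS}
\beta_{\dR}(\fY) \ge \beta_{\ett}(\fY),
\end{equation}
and the difference is twice the number of cyclic torsion summands in the cohomology of this complex. If $t(\fY)$ denotes the minimal number of generators of the torsion submodule of $\bigoplus_i H^i_{\crys}(\fY_k/W(k))$, the universal coefficient theorem gives
\begin{equation} \label{eq:UCT}
\beta_{\dR}(\fY) = \dim H^*(Y(\C), \Q) + 2\, t(\fY).
\end{equation}

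The inequality \eqref{eq:BMS} can be strict. There is an example over $\Z_2$ in \cite[\S 2.1]{BMS}, and the phenomenon is studied further by Li and Liu \cite{LL}. Gabber and Li \cite{GL} ask what can be said about crystalline torsion when \'etale torsion vanishes, and they bound its exponent from above. The example of \cite{BMS} is made by choosing a degeneration of finite flat group schemes, and it says nothing about other varieties with the same topology. This leaves open the possibility that \eqref{eq:BMS} is the only lower bound imposed by topology, in the sense that equality can always be reached by a better choice of complex structure and model.

\subsection{Main results}
Our main theorem rules this out.

\begin{mainthm} \label{mainthm:forced}
For every prime $p$ and every $N \ge 0$ there is a closed manifold $M$ with the following properties.
\begin{enumerate}[(1)]
\item $H^*(M, \Z)$ has no $p$-torsion, and $M$ is the complex fiber of a smooth projective scheme over $W(\cl\F_p)$.
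\item For every $K$ of residue characteristic $p$, and every smooth projective $\mO_K$-scheme $\fY$ such that $Y(\C)$ is homotopy equivalent to $M$, we have
$$t(\fY) > N \cdot \dim H^*(M, \Q).$$
In particular the crystalline cohomology of $\fY_k$ is never torsion free.
\end{enumerate}
\end{mainthm}

We deduce this from an explicit inequality.

\begin{mainthm} \label{mainthm:signature}
Let $\Sigma$ be a closed surface of genus $\gamma \ge 2$. Let $M_1, \dots, M_n$ be surface bundles over $\Sigma$ with fibers of genus $g \ge 2$, whose signatures all have absolute value $\sigma$. Assume that, for some prime $\ell \ne p$, the monodromy group of each $M_i$ on the mod $\ell$ homology of the fiber is an $\ell$-group. Put $b = 2g+2$. If $\fY$ is a smooth projective $\mO_K$-scheme such that $Y(\C)$ is homotopy equivalent to $M_1 \times_\Sigma \cdots \times_\Sigma M_n$, then
$$\beta_{\dR}(\fY) \ge \Big( \frac{\sigma \sqrt n}{8 b p^2} - 8 \gamma \Big)\, b^n, \qquad \text{whereas} \qquad \beta_{\ett}(\fY) \le (2\gamma + 2)\, b^n.$$
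\end{mainthm}

\begin{mainrmk}
Every surface bundle satisfies the condition on monodromy after passing to a finite cover of the base. No condition is placed on the ramification of $K$.
\end{mainrmk}

\begin{mainrmk}
Over $W(k)$, equality holds in \eqref{eq:BMS} in relative dimension less than $p-1$, by \cite{FM} and Poincar\'e duality. So the dimension of $M$ in Theorem \ref{mainthm:forced} has to grow with $p$. For fixed $N$ our manifolds have dimension $O(p^4)$, and they are aspherical. We do not know the smallest possible dimension, nor whether $M$ can be simply connected.
\end{mainrmk}

\subsection{The source of the torsion}
Over $\C$, a flat bundle of rank $r$ on a curve has at most $r$ independent horizontal sections, however many holomorphic sections it has. In characteristic $p$, a definite proportion of the sections can be turned into horizontal ones.

\begin{mainlemma} \label{mainlemma:horizontal}
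Let $S$ be a smooth projective curve of genus $\gamma \ge 2$ over $k$. There is an effective divisor $D$ on $S$ of degree at most $8\gamma$ with the following property. If $\mV$ is a vector bundle with connection on $S$ whose $p$-curvature $\psi$ satisfies $\psi^p = 0$, then
$$\dim H^0_{\dR}(S, \mV) \ge p^{-2}\, h^0\big(S, \mV(-(p^2-1)D)\big).$$
\end{mainlemma}

The condition $\psi^p = 0$ is stable under tensor products, and it holds for the Gauss--Manin connection of a family of curves. The signature of such a family is four times the degree of its Hodge bundle. In a tensor product of $n$ Gauss--Manin bundles, the slopes of the graded pieces of the Hodge filtration are therefore distributed like a random walk, and there are at least about $\sqrt n$ times as many sections as the rank. This proves Theorem \ref{mainthm:signature} when $\fY$ is a fiber product of smooth families of curves (Section \ref{sec:horizontal}). In Section \ref{sec:rigidity} we show that the homotopy type forces $\fY$ to be such a fiber product. In Section \ref{sec:example} we remove the $p$-torsion from singular cohomology, by twisting the factors with independent characters.

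\subsection{Fiber powers of other families}
The excess of de Rham cohomology is not special to curves. Over a base of any dimension we can determine its order of growth.

\begin{mainthm} \label{mainthm:powers}
Let $\fS$ be a connected smooth projective $\mO_K$-scheme of relative dimension $d \ge 1$, and let $f: \fX \ra \fS$ be smooth and projective with connected fibers. Assume that
\begin{itemize}
\item[--] the closed fibers of $f$ have torsion free crystalline cohomology;
\item[--] the period map of the complex family is immersive at some point.
\end{itemize}
Let $b$ be the sum of the Betti numbers of a fiber, and let $\fX^n$ be the $n$-fold fiber power of $\fX$ over $\fS$. Then, as $n \ra \infty$,
$$\beta_{\ett}(\fX^n) = O(b^n), \qquad \beta_{\dR}(\fX^n) \asymp n^{d/2} b^n, \qquad t(\fX^n) \asymp n^{d/2} b^n.$$
\end{mainthm}

The first hypothesis is automatic for curves, abelian varieties and complete intersections. So the theorem applies, at every prime of good reduction, to the Kuga fiber varieties over a compact Shimura variety of Hodge type and positive dimension. For large $n$, almost all of their de Rham cohomology in characteristic $p$ comes from crystalline torsion with no counterpart on the generic fiber.

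\begin{mainrmk}
In spirit Theorem \ref{mainthm:powers} is close to Petrov's liftable varieties with non-degenerate Hodge--de Rham spectral sequence \cite{Petrov}, which also exploit the behavior of tensor constructions in degree at least $p$. The statements and the methods are different.
\end{mainrmk}

\subsection*{Conventions}
Surfaces and surface bundles are closed, connected and oriented. A curve is smooth, projective and geometrically connected, and a family of curves is a smooth projective morphism whose fibers are curves. A fibration is a surjective morphism with connected fibers. For a bounded complex $\mK$ with coherent cohomology on a projective variety $Z$, we write $h^*(Z, \mK) = \sum_i \dim H^i(Z, \mK)$; this number is subadditive in exact triangles. We write $x_n \asymp y_n$ if $x_n/y_n$ lies between two positive constants for all large $n$.


\section{Horizontal sections in characteristic $p$} \label{sec:horizontal}

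\subsection{Nilpotent connections}
Recall from \cite[\S 5]{Katz} that the $p$-curvature of an integrable connection on a smooth $k$-scheme is given by the commuting $\mO$-linear operators $\psi(\partial) = \nabla_\partial^p - \nabla_{\partial^p}$. On a tensor product it acts as $\psi(\partial) \otimes 1 + 1 \otimes \psi(\partial)$. Consequently, for any power $q$ of $p$,
\begin{equation} \label{eq:tensor}
\text{the condition that $\psi(\partial)^q = 0$ for all $\partial$ is stable under tensor products.}
\end{equation}
We abbreviate this condition as $\psi^q = 0$. By \cite[Theorem 5.10]{Katz}, the Gauss--Manin connection on the $i$-th relative de Rham cohomology of a smooth proper morphism is nilpotent: any product of $i+1$ of the operators $\psi(\partial)$ vanishes.

The following argument extends the use of $\nabla_\partial^{p-1}$ in the proof of Cartier descent \cite[Theorem 5.1]{Katz}.

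\begin{proof}[Proof of Lemma \ref{mainlemma:horizontal}]
By Riemann--Roch there is a nonconstant rational function $x$ on $S$ of degree at most $\gamma+1$. After extracting $p$-th roots we may assume $dx \ne 0$. The polar divisor of $dx$ has degree at most $2(\gamma+1)$, so its divisor of zeros has degree at most $4\gamma$. Let $D$ be twice the divisor of zeros.

The vector field $\partial = d/dx$ is regular outside $D$. At a zero of $dx$ of order $m \ge 1$, the operator $\nabla_\partial$ lowers the order of vanishing of a section by at most $m + 1 \le 2m$. Hence $\nabla_\partial$ maps $\mV(-jD)$ to $\mV(-(j-1)D)$ for all $j \ge 1$. Since $\partial^p = 0$, we have $\nabla_\partial^{p^2} = \psi(\partial)^p = 0$.

Let $U = H^0(S, \mV(-(p^2-1)D))$, and let $U_j \subset U$ be the kernel of $\nabla_\partial^j$. Then $U_0 = 0$ and $U_{p^2} = U$. For $0 \le j < p^2$, the $k$-linear operator $\nabla_\partial^j$ embeds $U_{j+1}/U_j$ into the space of global sections of $\mV$ killed by $\nabla_\partial$. This space is $H^0_{\dR}(S, \mV)$, so $\dim U \le p^2 \dim H^0_{\dR}(S, \mV)$.
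\end{proof}

\subsection{Fiber products of families of curves}

\begin{proposition} \label{prop:char_p}
Let $S$ be a curve of genus $\gamma \ge 2$ over $k$. Let $f_i: X_i \ra S$, for $1 \le i \le n$, be families of curves of genus $g \ge 2$ with $\deg f_{i*} \omega_{X_i/S} = \sigma/4 \ge 0$. Put $b = 2g+2$. Then
$$\dim H^*_{\dR}(X_1 \times_S \cdots \times_S X_n) \ge \Big( \frac{\sigma \sqrt n}{8 b p^2} - 8 \gamma \Big)\, b^n.$$
\end{proposition}

\begin{proof}
Let $\mH_i$ be the total relative de Rham cohomology of $X_i/S$, a vector bundle of rank $b$. The total relative de Rham cohomology of the fiber product is $\mV = \mH_1 \otimes \cdots \otimes \mH_n$. We have $\psi^2 = 0$ on each $\mH_i$, so $\psi^p = 0$ on $\mV$ by \eqref{eq:tensor}.

The Leray spectral sequence for de Rham cohomology has three columns $H^a_{\dR}(S, \mV)$, $a = 0,1,2$, so the middle column survives. The Euler characteristic of the de Rham complex of $\mV$ is $(2-2\gamma) b^n < 0$. Therefore
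\begin{equation} \label{eq:Leray}
\dim H^*_{\dR}(X_1 \times_S \cdots \times_S X_n) \ge \dim H^1_{\dR}(S, \mV) \ge \dim H^0_{\dR}(S, \mV).
\end{equation}

Next we find a subbundle of $\mV$ of large degree. Each $\mH_i$ has a three step filtration. The first step is $f_{i*}\omega_{X_i/S}$, the middle graded piece is the trivial bundle of rank $2$ given by the cohomology in degrees $0$ and $2$, and the last graded piece is the dual of the first. Give these pieces the weights $1, 0, -1$. A piece of weight $w$ has slope $w \sigma/4g$. Let $\mF \subset \mV$ be the step of the tensor product filtration where the total weight is positive. Then
$$\deg \mF = b^n \cdot \frac{\sigma}{4g} \cdot \frac{\mathbf{E}|Z|}{2},$$
where $Z$ is a sum of $n$ independent random variables taking the values $1, 0, -1$ with probabilities $g/b, 2/b, g/b$. Put $v = g/(g+1)$. We have $\mathbf{E} Z^2 = nv$ and $\mathbf{E} Z^4 = nv + 3n(n-1)v^2 \le 3 n^2 v^2$. H\"older's inequality gives
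$$\mathbf{E}|Z| \ge (\mathbf{E} Z^2)^{3/2} (\mathbf{E} Z^4)^{-1/2} \ge \sqrt{nv/3}.$$
As $3g(g+1) \le b^2$, it follows that $\deg \mF \ge \sigma \sqrt n\, b^n/8b$.

Finally, let $D$ be as in Lemma \ref{mainlemma:horizontal}. By Riemann--Roch,
$$h^0\big(\mF(-(p^2-1)D)\big) \ge \deg \mF - b^n\big(8\gamma(p^2-1) + \gamma - 1\big) \ge \Big( \frac{\sigma \sqrt n}{8b} - 8 \gamma p^2 \Big) b^n.$$
The proposition follows from that lemma and \eqref{eq:Leray}.
\end{proof}


\section{The rigidity of fiber products} \label{sec:rigidity}

In this section we show that a scheme $\fY$ as in Theorem \ref{mainthm:signature} is a fiber product of families of curves, first over $\C$ and then over $\mO_K$. We use the following known results.

\begin{theorem}[Siu, Beauville, Catanese; see {\cite{Siu, Catanese} and \cite[Chapter 2]{Py}}] \label{thm:Siu}
Let $Z$ be a connected smooth projective complex variety, and let $\phi$ be a surjection from $\pi_1(Z)$ onto the fundamental group of a surface of genus at least $2$. Then there is a fibration $Z \ra B$ onto a curve such that $\phi$ factors through $\pi_1^{\mathrm{orb}}(B)$, where the orbifold structure records the multiple fibers. For a smooth fiber $F$, the sequence $\pi_1(F) \ra \pi_1(Z) \ra \pi_1^{\mathrm{orb}}(B) \ra 1$ is exact.
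\end{theorem}

Since surface groups are torsion free, $\phi$ then factors through $\pi_1(B)$.

\begin{theorem} \label{thm:extension}
\begin{enumerate}[(1)]
\item \textup{(Oda, Tamagawa \cite[\S 5]{Tamagawa})} A curve of genus at least $2$ over a discretely valued field of residue characteristic different from $\ell$ has good reduction if and only if the outer action of inertia on its geometric pro-$\ell$ fundamental group is trivial.
\item \textup{(Moret-Bailly \cite{MB})} On a regular noetherian scheme, a family of curves of genus at least $2$ defined outside a closed subset of codimension at least $2$ extends to a family of curves.
\item \textup{(\cite[Proposition 6.2]{GLL})} Let $T$ be a regular integral noetherian scheme, and let $P \ra T$ be a proper morphism whose geometric fibers contain no rational curves. Then every rational section of $P \ra T$ extends to a section.
\end{enumerate}
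\end{theorem}

\subsection{The complex structure}
For $n=1$ the next proposition is a known characterization of Kodaira fibrations, due to Kotschick \cite{Kotschick} and Hillman \cite{Hillman}.

\begin{proposition} \label{prop:complex}
Let $M_1, \dots, M_n$ be surface bundles with fibers of genus $g \ge 2$ over a surface $\Sigma$ of genus $\gamma \ge 2$. Let $Y$ be a smooth projective complex variety homotopy equivalent to $M_1 \times_\Sigma \cdots \times_\Sigma M_n$. Then there are a curve $S$ and families of curves $X_i \ra S$ such that $Y \cong X_1 \times_S \cdots \times_S X_n$, and such that the surjection $\pi_1(X_i) \ra \pi_1(S)$ is isomorphic to $\pi_1(M_i) \ra \pi_1(\Sigma)$.
\end{proposition}

\begin{proof}
The variety $Y$ is aspherical of dimension $n+1$. Its fundamental group $\Gamma$ is an extension of $\pi_1(\Sigma)$ by $R = R_1 \times \cdots \times R_n$, where $R_i$ is the fundamental group of the fiber of $M_i$. Each $R_i$ is normal in $\Gamma$.

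\emph{Step 1: the base.} Apply Theorem \ref{thm:Siu} to $\Gamma \ra \pi_1(\Sigma)$, and let $f: Y \ra S$ be the resulting fibration. The kernel of $\pi_1^{\mathrm{orb}}(S) \ra \pi_1(\Sigma)$ is the image of $R$. It is a finitely generated normal subgroup of infinite index in a cocompact Fuchsian group, so it is trivial. Thus $\pi_1^{\mathrm{orb}}(S) = \pi_1(S) = \Gamma/R$, and $\pi_1(F)$ maps onto $R$ for every smooth fiber $F$.

The pullback of $Y$ to the universal cover of $S$ is a $K(R,1)$, so it is homotopy equivalent to a product of $n$ surfaces. The inclusion of $F$ in $Y$ lifts to this cover. As the class of $F$ in $H_{2n}(Y, \Q)$ is nonzero, the map $F \ra K(R,1)$ has nonzero degree. In particular $H^*(R, \Q) \ra H^*(F, \Q)$ is injective.

\emph{Step 2: $b_1(F) = 2gn$.} Let $j: S^\circ \hookrightarrow S$ be the locus over which $f$ is smooth, and let $\mathbb{V}^a$ be the restriction of $R^a f_* \Q$ to $S^\circ$. Let $\mathbb{W}^a$ be the local system on $S$ with fiber $H^a(R, \Q)$. By Step 1 and Deligne's semisimplicity theorem \cite[4.2.6]{Deligne}, we can write $\mathbb{V}^a = j^*\mathbb{W}^a \oplus \mathbb{U}^a$. The decomposition theorem \cite[6.2.5]{BBD} shows that $\bigoplus_a j_* \mathbb{V}^a[-a]$ is a direct summand of $Rf_* \Q$. Hence
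$$b_2(Y) \ge h^2(S, \Q) + h^1(S, \mathbb{W}^1) + h^0(S, \mathbb{W}^2) + h^1(S, j_* \mathbb{U}^1).$$
By the Hochschild--Serre spectral sequence for $R \subset \Gamma$, the sum of the first three terms is already at least $b_2(Y)$. So $H^1(S, j_*\mathbb{U}^1) = 0$. But the Euler characteristic of $j_* \mathbb{U}^1$ is at most $(2 - 2\gamma) \rk \mathbb{U}^1$. Therefore $\mathbb{U}^1 = 0$.

\emph{Step 3: the factors.} By Theorem \ref{thm:Siu}, the surjection $\pi_1(F) \ra R_i$ factors through $\pi_1(B_i)$ for a fibration $F \ra B_i$ onto a curve, whose genus is then at least $g$. The map $F \ra K(R,1)$ factors up to homotopy through $B_1 \times \cdots \times B_n$. So $F \ra B_1 \times \cdots \times B_n$ has nonzero degree, and it induces an injection on rational cohomology. By Step 2 each $B_i$ has genus exactly $g$. Surface groups are Hopfian, so $\pi_1(B_i) = R_i$.

This holds for every smooth fiber. Thus the local subsystem of $\mathbb{V}^1$ with fiber $H^1(R_i, \Q)$ is a sub-variation of Hodge structure. It defines a quotient of the relative Albanese scheme of $f$ over $S^\circ$, whose fibers are the Jacobians of the curves $B_i$. Let $X_i^\circ$ be the image of $f^{-1}(S^\circ)$ in the corresponding quotient of the Albanese torsor. After shrinking $S^\circ$, this is a family of curves with fibers $B_i$. The outer action of $\pi_1(S^\circ)$ on $\pi_1(B_i) = R_i$ is induced by conjugation in $\Gamma$, so it factors through $\pi_1(S)$. By Theorem \ref{thm:extension}(1), $X_i^\circ$ extends to a family of curves $X_i \ra S$.

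\emph{Step 4: conclusion.} The variety $P = X_1 \times_S \cdots \times_S X_n$ contains no rational curves. By Theorem \ref{thm:extension}(3), the rational map from $Y$ to $P$ is a morphism $u$. On fundamental groups $u$ induces the identity of $\pi_1(S)$ and the identity of $R$. Both varieties are aspherical, so $u$ is a homotopy equivalence. It contracts no curve, because a curve in $Y$ has nonzero homology class. Hence $u$ is finite of degree $1$, and so it is an isomorphism. Finally $\pi_1(X_i) = \Gamma/\prod_{i' \ne i} R_{i'} = \pi_1(M_i)$.
\end{proof}

\subsection{The smooth model}
The next argument follows the method of Nagamachi \cite{Nagamachi}. Our hypothesis on monodromy takes the place of the assumption made there that $p$ is large.

\begin{proposition} \label{prop:model}
Let $S$ be a curve of genus at least $2$ over $K$, and let $X_i \ra S$ be families of curves of genus at least $2$. Assume that, for some $\ell \ne p$, the geometric monodromy group of each $X_i$ on the mod $\ell$ homology of the fiber is an $\ell$-group. Let $\fY$ be a smooth projective model of $Y = X_1 \times_S \cdots \times_S X_n$ over $\mO_K$. Then $S$ has a smooth projective model $\fS$, each $X_i$ extends to a family of curves $\fX_i \ra \fS$, and $\fY \cong \fX_1 \times_\fS \cdots \times_\fS \fX_n$.
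\end{proposition}

\begin{proof}
For a geometrically connected variety $Z$, let $\Delta_Z$ be the maximal pro-$\ell$ quotient of its geometric fundamental group. If $Z$ is defined over $K$, let $\Pi_Z$ be the quotient of $\pi_1(Z)$ which is an extension of $\Gal_K$ by $\Delta_Z$. Recall that $\Delta_Z$ has trivial center when $Z$ is a curve of genus at least $2$. Fix $i$ and write $X = X_i$.

By the specialization theorem \cite[X]{SGA1}, the map from $\Pi_Y$ to the maximal pro-$\ell$ quotient of $\pi_1(\fY)$ restricts to an isomorphism on $\Delta_Y$. So its kernel $G$ centralizes $\Delta_Y$ and maps isomorphically onto $\Gal_K$. The maps $\Delta_Y \ra \Delta_X \ra \Delta_S$ are surjective. Hence the images $G_X \subset \Pi_X$ and $G_S \subset \Pi_S$ of $G$ centralize $\Delta_X$ and $\Delta_S$, and they surject onto $\Gal_K$.

In particular the outer action of $\Gal_K$ on $\Delta_S$ is trivial, and $S$ has a smooth projective model $\fS$ by Theorem \ref{thm:extension}(1). As $\Delta_S$ has trivial center, $G_S$ is the whole centralizer of $\Delta_S$ in $\Pi_S$. For the same reason, so is the kernel of the map from $\Pi_S$ to the maximal pro-$\ell$ quotient of $\pi_1(\fS)$. Let $\xi$ be the generic point of $\fS_k$, and let $I_\xi \subset \Gal_{K(S)}$ be an inertia group at $\xi$. Its image in $\pi_1(\fS)$ is trivial, so its image in $\Pi_S$ lies in $G_S$.

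Let $F$ be the geometric generic fiber of $X \ra S$. We claim that
$$1 \ra \Delta_F \ra \Pi_X \ra \Pi_S \ra 1$$
is exact. Only injectivity needs proof. The automorphisms of $\Delta_F$ which act trivially on $H_1(F, \F_\ell)$ form a pro-$\ell$ group. By our hypothesis, the conjugation action of $\pi_1(X_{\cl K})$ on $\Delta_F$ therefore factors through $\Delta_X$. So the kernel of $\Delta_F \ra \Delta_X$ is central, hence trivial.

The outer action of $\Gal_{K(S)}$ on $\Delta_F$ is induced by this extension. The subgroup $G_S$ acts trivially, since it is the image of $G_X$, which centralizes $\Delta_F$. So $I_\xi$ acts trivially. By Theorem \ref{thm:extension}(1) the family $X$ extends over $\xi$, and by Theorem \ref{thm:extension}(2) it extends to a family of curves $\fX_i \ra \fS$.

Put $\fP = \fX_1 \times_\fS \cdots \times_\fS \fX_n$. Its geometric fibers over $\mO_K$ contain no rational curves. By Theorem \ref{thm:extension}(3), the identity of $Y$ extends to a proper birational morphism $u: \fY \ra \fP$. Since $\fP$ is normal, $u$ is an isomorphism over the generic point of $\fP_k$. The Jacobian determinant of $u$ vanishes along a divisor contained in the irreducible scheme $\fY_k$, and this divisor is not all of $\fY_k$. So it is empty. Thus $u$ is \'etale, proper and birational, hence an isomorphism.
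\end{proof}

\subsection{The signature inequality}

\begin{proof}[Proof of Theorem \ref{mainthm:signature}]
The bound on $\beta_{\ett}$ follows from the Leray spectral sequence over $\Sigma$, which has a cell decomposition with $2\gamma+2$ cells.

A finite extension of $K$ does not change $\fY_k$. So by Propositions \ref{prop:complex} and \ref{prop:model} we may assume that $\fY = \fX_1 \times_\fS \cdots \times_\fS \fX_n$, where $\fS$ has genus $\gamma$, the $f_i: \fX_i \ra \fS$ are families of curves of genus $g$, and $X_i(\C)$ is homotopy equivalent to $M_i$. The signature theorem and Grothendieck--Riemann--Roch give
\begin{equation} \label{eq:signature}
\mathrm{sign}(X_i(\C)) = \tfrac13\, \omega_{X_i/S}^2 = 4 \deg f_{i*} \omega_{X_i/S},
\end{equation}
as in \cite{Atiyah}. The degree of the Hodge bundle of a complex family is nonnegative, so it equals $\sigma/4$. The degree is the same on the special fiber, and Proposition \ref{prop:char_p} applies.
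\end{proof}


\section{A homotopy type without $p$-torsion} \label{sec:example}

In this section we prove Theorem \ref{mainthm:forced}. Fix a prime $\ell \in \{2,3\}$ different from $p$, and an integer $n \ge 1$. We work over $W = W(\cl\F_p)$, where $\mu_\ell$ is a constant group.

\subsection{Twisted Kodaira fibrations}
We start from the construction of Kodaira and Atiyah \cite{Kodaira, Atiyah}, carried out over $W$.

\begin{construction} \label{con:Kodaira}
Let $\fT$ be a connected \'etale $\mu_\ell$-cover of a curve of genus $2$ over $W$. It has genus $\ell+1$, and a generator $\tau$ of the covering group acts without fixed points. Let $J$ be the Jacobian of $\fT$. Pull back multiplication by $\ell$ on $J$ along the map $\fT \ra J$ given by $x \mapsto \mO(x - \tau x)$, and let $\rho: \fS \ra \fT$ be a connected component of the resulting \'etale cover. Let $Z_1, Z_2 \subset \fS \times \fT$ be the graphs of $\rho$ and $\tau\rho$. They are disjoint.

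By construction $\mO(Z_1 - Z_2) \cong \mathcal{L}^{\ell} \otimes \mathrm{pr}_1^* \mathcal{N}$ for line bundles $\mathcal{L}$ on $\fS \times \fT$ and $\mathcal{N}$ on $\fS$. Restriction to $\fS \times \{y\}$, for $y \in \fT(W)$, shows that $\ell$ divides $\deg \mathcal{N}$. As $W$ is strictly henselian and $\ell \ne p$, the bundle $\mathcal{N}$ is an $\ell$-th power, and hence so is $\mO(Z_1 - Z_2)$. An $\ell$-th root defines a normal $\mu_\ell$-cover $\fX \ra \fS \times \fT$, totally ramified along $Z_1 \cup Z_2$ and \'etale elsewhere. Then $\fX \ra \fS$ is a family of curves of genus $g = \ell(\ell+1)$.
\end{construction}

Now replace $\fS$ by a connected finite \'etale cover, and $\fX$ by its pullback. We choose the cover so that the mod $\ell$ cohomology of the fibers of $\fX \ra \fS$ becomes constant, and so that the genus $\gamma$ of $\fS$ satisfies
$$2\gamma \ge n + |\mathrm{GL}_{2g}(\F_p)|.$$
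On the generic fiber, $\omega_{X/S}$ is the pullback of the $\Q$-divisor $\mathrm{pr}_2^* K_T + (1 - \frac1\ell)(Z_1 + Z_2)$. We have $\mathrm{pr}_2^* K_T \cdot Z_j = 2\gamma - 2 = -Z_j^2$. So by \eqref{eq:signature} the signature of $X(\C)$ is
\begin{equation} \label{eq:sigma}
\sigma = \frac{4(\ell^2-1)}{3\ell}(\gamma - 1) \ge 2(\gamma - 1) \ge \gamma.
\end{equation}

Let $\pi = \pi_1(S(\C))$, and let $\pi' \subset \pi$ be the kernel of the monodromy on the mod $p$ cohomology of the fiber $F$ of $X$. The kernel of $\Hom(\pi, \mu_\ell) \ra \Hom(\pi', \mu_\ell)$ is $\Hom(\pi/\pi', \mu_\ell)$, whose dimension is at most $|\mathrm{GL}_{2g}(\F_p)|$. By the choice of $\gamma$, there are characters $\chi_1, \dots, \chi_n: \pi \ra \mu_\ell$ whose restrictions to $\pi'$ are linearly independent. In other words,
\begin{equation} \label{eq:independent}
(\chi_1, \dots, \chi_n): \pi' \ra \mu_\ell^n \quad \text{is surjective.}
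\end{equation}
By smooth and proper base change, $\chi_i$ comes from a $\mu_\ell$-torsor on $\fS$. Let $\fX_i \ra \fS$ be the twist of $\fX$ by this torsor, and put
$$\fY_n = \fX_1 \times_\fS \cdots \times_\fS \fX_n, \qquad M = Y_n(\C).$$
The scheme $\fY_n$ is smooth and projective over $W$.

\subsection{The cohomology of $M$}

\begin{lemma} \label{lemma:torsion_free}
$H^*(M, \Z_p)$ is torsion free.
\end{lemma}

\begin{proof}
The group $A = \mu_\ell^n$ acts on $M$ over $S(\C)$, with quotient $(S \times T^n)(\C)$. Its order is prime to $p$, so we have the averaging idempotent $e \in \Z_p[A]$. The summand $e H^*(M, \Z_p)$ is the cohomology of the quotient, which is torsion free.

The complementary summand is computed by the Leray spectral sequence for the local systems $\mathbb{L}^j$ on $S(\C)$ with fibers $(1-e) H^j(F^n, \Z_p)$. These fibers are free $\Z_p$-modules. The group $A$ has no invariants and no coinvariants on $\mathbb{L}^j/p$, and $\pi'$ acts on $\mathbb{L}^j/p$ through the surjection \eqref{eq:independent}. Therefore
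$$H^0(S(\C), \mathbb{L}^j/p) = H^2(S(\C), \mathbb{L}^j/p) = 0.$$
It follows that the perfect complex $R\Gamma(S(\C), \mathbb{L}^j)$ is a free $\Z_p$-module placed in degree $1$. So $(1-e) H^{j+1}(M, \Z_p) = H^1(S(\C), \mathbb{L}^j)$ is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:forced}]
Put $b = 2g+2$, which depends only on $\ell$. Choose $n$ with
$$\sqrt n > 8 b p^2 (6N + 11),$$
and let $M$ be the manifold constructed above. Part (1) is Lemma \ref{lemma:torsion_free}.

Each $X_i$ becomes isomorphic to $X$ over a finite \'etale cover of $S$, so it has signature $\sigma$. Its mod $\ell$ monodromy factors through $\chi_i$, so it is an $\ell$-group. Thus Theorem \ref{mainthm:signature} applies to any $\fY$ as in part (2). With \eqref{eq:sigma} it gives
$$\beta_{\dR}(\fY) > (6N+3)\, \gamma\, b^n \ge (2N+1)(2\gamma+2)\, b^n \ge (2N+1) \dim H^*(M, \Q).$$
Part (2) now follows from \eqref{eq:UCT}.
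\end{proof}


\section{Fiber powers over a base of any dimension} \label{sec:powers}

It remains to prove Theorem \ref{mainthm:powers}. The main new difficulty is that the Leray spectral sequence need not degenerate modulo $p$, and for $d > 1$ no column of it is sure to survive. We therefore work with the whole Gauss--Manin complex.

\subsection{The coherent cohomology of tensor powers}

\begin{lemma} \label{lemma:upper}
Let $\mH$ be a vector bundle of rank $b$ on a projective variety $Z$, with $\det \mH$ of finite order. Let $\mK$ be a bounded complex of coherent sheaves whose cohomology is supported in dimension at most $e$. Then $h^*(Z, \mH^{\otimes n} \otimes \mK) = O(n^{e/2} b^n)$.
\end{lemma}

\begin{proof}
We argue by induction on $e$. By d\'evissage it suffices, for each integral closed subscheme $Z' \subset Z$ of dimension $e$, to treat one complex supported on $Z'$ which is generically isomorphic to $\mO_{Z'}$. Choose a projective birational morphism $u: Z'' \ra Z'$ such that $u^* \mH$ has a filtration with line bundles $L_1, \dots, L_b$ as graded pieces, and take $\mK = Ru_* \mO_{Z''}$. By the projection formula,
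$$h^*(Z, \mH^{\otimes n} \otimes \mK) \le b^n\, \mathbf{E}\, h^*(Z'', L_1^{a_1} \otimes \cdots \otimes L_b^{a_b}),$$
where $a_i$ is the number of occurrences of $i$ in a uniformly random word of length $n$ in the letters $1, \dots, b$. For integers $c_i$ we have the standard estimate $h^*(Z'', \bigotimes L_i^{c_i}) = O((1 + \max |c_i|)^e)$. Since $\bigotimes L_i$ has finite order, this gives $h^*(Z'', \bigotimes L_i^{a_i}) = O((1 + \max |a_i - n/b|)^e)$. Each $a_i$ is binomial with mean $n/b$, so the expectation is $O(n^{e/2})$.
\end{proof}

For the matching lower bound we work in characteristic $0$. By Schur--Weyl duality, $(\C^b)^{\otimes n}$ is a direct sum of Schur functors $\mathbb{S}_\mu(\C^b)$. Give a partition $\mu$ of $n$ the probability equal to the dimension of its isotypic component divided by $b^n$, and write $\bar\mu$ for its image in $\R^b/\R(1, \dots, 1)$. We use the central limit theorem of Kerov and Johansson (see \cite{Kuperberg}): the law of $\bar\mu/\sqrt n$ converges weakly to that of the spectrum of a traceless Gaussian Hermitian matrix. The limit has positive density on the open dominant chamber.

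\begin{lemma} \label{lemma:lower}
Let $\mH$ be a vector bundle of rank $b$ on a smooth projective complex variety $S$ of dimension $d \ge 1$, with $\det \mH$ of finite order. Suppose that there is a chain of subbundles $\mF_j \subset \mH$ such that $\lambda = \bigotimes_j \det \mF_j$ is big. Then for every line bundle $L$ there is $c > 0$ such that $h^0(S, \mH^{\otimes n} \otimes L) \ge c\, n^{d/2} b^n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $u: P \ra S$ be the bundle of full flags in $\mH$, of relative dimension $r = b(b-1)/2$. For $\mu \in \Z^b$ let $L_\mu$ be the usual line bundle on $P$, so that $u_* L_\mu = \mathbb{S}_\mu(\mH)$ for dominant $\mu$. Let $\nu$ be the sum of the fundamental weights corresponding to the ranks of the $\mF_j$. The chain $(\mF_j)$ gives an embedding $\lambda \subset \mathbb{S}_\nu(\mH)$, so $L_\nu \otimes u^* \lambda^{-1}$ is effective. If $\delta$ is strictly dominant, then $L_\delta$ is relatively ample and $L_\delta \otimes u^* \lambda^m$ is big for large $m$. Hence $L_{\delta + m\nu}$ is big.

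Fix an ample line bundle $A$ on $P$. Bigness is an open condition, so there are strictly dominant weights $\mu_1, \dots, \mu_{b-1}$ such that the $L_{\mu_i}$ are big and the $\bar\mu_i$ form a basis. After scaling, we may assume that each $L_{\mu_i} \otimes A^{-1}$ is effective. Let $B$ be the open set of all $\sum x_i \bar\mu_i$ with $1 < x_i < 2$.

Suppose that $\bar\mu \in \sqrt n\, B$. Modulo $\Z(1, \dots, 1)$ we can write $\mu = \sum a_i \mu_i + \mu'$, with integers $a_i \ge \sqrt n - 1$ and with $\mu'$ in a fixed finite set. Since $\det \mH$ has finite order, $L_\mu \otimes u^* L$ contains $A^{\sum a_i} \otimes L'$, where $L'$ lies in a fixed finite set of line bundles. So for large $n$ the dimension $h^0(S, \mathbb{S}_\mu(\mH) \otimes L)$ is at least a positive constant times $n^{(d+r)/2}$. By Weyl's dimension formula $\rk \mathbb{S}_\mu(\mH) = O(n^{r/2})$. Therefore
$$h^0(S, \mathbb{S}_\mu(\mH) \otimes L) \ge c'\, n^{d/2} \rk \mathbb{S}_\mu(\mH)$$
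with $c' > 0$ independent of $n$ and $\mu$. By the central limit theorem, the summands with $\bar\mu \in \sqrt n\, B$ account for a proportion of the rank of $\mH^{\otimes n}$ which is bounded below. We conclude by summing over them.
\end{proof}

\subsection{Lifting sections by d\'ecalage}
The operator $\eta$ of \cite[\S 6]{BMS} lets us pass from cohomology sheaves to complexes, at the cost of a twist which does not depend on $n$.

\begin{lemma} \label{lemma:decalage}
Let $S$ be a projective variety of dimension $d$ with an ample line bundle $A$. Let $E$ be a bounded complex of vector bundles on $S$ whose cohomology sheaves $\mH^i$ are locally free, and put $\mH = \bigoplus \mH^i$. Then there is an integer $m$ such that, for all $n$,
$$h^*(S, E^{\otimes n}) \ge h^0(S, \mH^{\otimes n} \otimes A^{-m}).$$
\end{lemma}

\begin{proof}
By Serre vanishing there is an invertible ideal $\mI \cong A^{-a}$ such that $H^r(S, \sHom(\mH, \mH) \otimes \mI^{-s}) = 0$ for all $r, s \ge 1$. Consider the complex $\eta E$ with terms
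$$(\eta E)^i = \{ x \in \mI^i E^i : dx \in \mI^{i+1} E^{i+1} \}.$$
Locally $E$ is the direct sum of its cohomology and a contractible complex. So $\eta E$ is a complex of vector bundles with cohomology sheaves $\mI^i \mH^i$. The obstructions to splitting it in the derived category lie in the groups
$$\mathrm{Ext}^{i-j+1}(\mI^i \mH^i, \mI^j \mH^j), \qquad j < i,$$
which vanish by the choice of $\mI$. So $\eta E$, and hence $(\eta E)^{\otimes n}$, is isomorphic in the derived category to the sum of its shifted cohomology sheaves.

Fix $n$ and $j$. Let $\mV^j$ be the $j$-th cohomology sheaf of $E^{\otimes n}$, and put $Q = (\eta E)^{\otimes n} \otimes \mI^{d+1-j}$. We have $Q^i \subset \mI^{i+d+1-j} (E^{\otimes n})^i$, and this is contained in $(E^{\otimes n})^i$ for $i \ge j-d-1$. We get a map
$$\tau^{\ge j-d} Q \ra \tau^{\ge j-d} E^{\otimes n},$$
which induces the inclusion $\mI^{d+1} \mV^j \subset \mV^j$ on cohomology sheaves in degree $j$. The source is split, so every global section of $\mI^{d+1} \mV^j$ lifts to $H^j(S, \tau^{\ge j-d} E^{\otimes n})$. It lifts further to $H^j(S, E^{\otimes n})$, since $H^{j+1}(S, \tau^{<j-d} E^{\otimes n}) = 0$ for dimension reasons. Summing over $j$ proves the lemma with $m = a(d+1)$.
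\end{proof}

\subsection{Comparison with de Rham cohomology}
Let $S$ be a connected smooth projective variety of dimension $d$ over $k$, with relative Frobenius $\Fr: S \ra S'$. Let $\mD$ be its sheaf of crystalline differential operators, so that a $\mD$-module is a module with integrable connection. The $p$-curvature identifies $\mathrm{Sym}\, T_{S'}$ with the center of $\Fr_* \mD$, over which $\Fr_*\mD$ is locally free of finite rank \cite[\S\S 1--2]{BMR}. Let $\mathcal{J} \subset \mathrm{Sym}\, T_{S'}$ be the augmentation ideal. For a bounded complex $V$ of $\mD$-modules we view the de Rham complex
$$\DR(V) = \Fr_* R\sHom_\mD(\mO_S, V) \simeq \Fr_*(V \otimes \Omega_S^\bullet)$$
as a complex of $\mO_{S'}$-modules.

Let $f: X \ra S$ be smooth and projective. We use the standard formalism of direct images of $\mD$-modules (\cite[\S 2]{Berthelot}, in level $0$). The complex $Rf_* \Omega^\bullet_{X/S}$ underlies an object $\mE \in D^b(\mD)$, whose cohomology sheaves $\mH^i$ carry the Gauss--Manin connection. The object attached to the fiber power $X^n \ra S$ is the derived tensor power $\mE^{\otimes n}$ over $\mO_S$, and
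$$R\Gamma_{\dR}(X^n) = R\Gamma(S', \DR(\mE^{\otimes n})).$$

\begin{lemma} \label{lemma:representative}
$\mE$ is represented by a bounded complex $E$ of $\mD$-modules which are vector bundles on $S$ and are killed by a power of $\mathcal{J}$.
\end{lemma}

\begin{proof}
Represent $\mE$ by a bounded complex $P$ of coherent $\mD$-modules, with cycles $Z^i$. By Katz's theorem its cohomology is killed by a power of $\mathcal{J}$. Define submodules $Q^i = dQ^{i-1} + \mathcal{J}^{m_i} P^i$ by increasing induction on $i$, as follows. The module $Z^i/dQ^{i-1}$ is killed by a power of $\mathcal{J}$. So by the Artin--Rees lemma we can choose $m_i$ with $Z^i \cap \mathcal{J}^{m_i} P^i \subset dQ^{i-1}$. Then $Q$ is an acyclic subcomplex, and $P/Q$ is killed by some $\mathcal{J}^m$.

The sheaf $\mD/\mathcal{J}^m \mD$ is a vector bundle on $S$. Resolve $P/Q$ on the left by finite sums of modules $(\mD/\mathcal{J}^m \mD) \otimes_{\mO_S} L$, with $L$ a line bundle. Since $S$ is regular, a sufficiently distant canonical truncation of this resolution consists of vector bundles.
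\end{proof}

The following proposition replaces Lemma \ref{mainlemma:horizontal}.

\begin{proposition} \label{prop:comparison}
Assume that $\mH = \bigoplus \mH^i$ is locally free of rank $b$, with determinant of finite order. Then $\dim H^*_{\dR}(X^n) = O(n^{d/2} b^n)$, and there is a constant $c$ such that
$$h^*(S, E^{\otimes n}) \le c \dim H^*_{\dR}(X^n) + O(n^{(d-1)/2} b^n).$$
\end{proposition}

\begin{proof}
For a coherent sheaf $\mK$ on $S'$, put $\phi_n(\mK) = h^*(S', \DR(E^{\otimes n}) \otimes^{L} \mK)$. Then $\phi_n(\mO_{S'}) = \dim H^*_{\dR}(X^n)$. Filter the de Rham complex by the degree of forms, and $E^{\otimes n}$ by its canonical truncations. The projection formula and Lemma \ref{lemma:upper} give
\begin{equation} \label{eq:phi}
\phi_n(\mK) \le \sum_a h^*(S, \mH^{\otimes n} \otimes \Omega^a_S \otimes \Fr^* \mK) = O(n^{e/2} b^n),
\end{equation}
where $e$ is the dimension of the support of $\mK$. This proves the first assertion. If $\mK$ is a vector bundle of rank $r$, then $\mK$ and $\mO_{S'}^{r}$ have a common subsheaf with torsion quotients. So \eqref{eq:phi} also gives
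\begin{equation} \label{eq:untwist}
\phi_n(\mK) \le r\, \phi_n(\mO_{S'}) + O(n^{(d-1)/2} b^n).
\end{equation}

Choose a power $q = p^s$ such that $\psi^q = 0$ on the terms of $E$. By \eqref{eq:tensor}, the same holds on the terms of $E^{\otimes n}$ for every $n$. Let $\mathcal{J}^{[q]}$ be the ideal generated by the $q$-th powers of sections of $T_{S'}$, and put $\mathcal{Q} = \mD/\mathcal{J}^{[q]} \mD$. We compute $\Fr_* R\sHom_\mD(\mathcal{Q}, E^{\otimes n})$ in two ways.

First, $\mathcal{J}^{[q]}$ is locally generated by a regular sequence. So $\mathcal{Q}$ has a Koszul resolution with terms $\mD \otimes_{\mO_{S'}} \bigwedge^a \mathcal{T}$, where $\mathcal{T}$ is the pullback of $T_{S'}$ by the $s$-th power of the absolute Frobenius. The Koszul differentials act by zero on $E^{\otimes n}$. Hence our complex contains $\Fr_* E^{\otimes n}$ as a direct summand.

Second, the $\mathcal{J}$-adic filtration of $\mathcal{Q}$ is finite, and its graded pieces are vector bundles with zero $p$-curvature. By Cartier descent they have the form $\Fr^* \mK_a$, for vector bundles $\mK_a$ on $S'$. So our complex is a successive extension of the complexes $\DR(E^{\otimes n}) \otimes \mK_a^\vee$.

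Comparing the two descriptions gives $h^*(S, E^{\otimes n}) \le \sum_a \phi_n(\mK_a^\vee)$. The bundles $\mK_a$ do not depend on $n$, so \eqref{eq:untwist} completes the proof.
\end{proof}

\subsection{The growth of torsion}

\begin{proof}[Proof of Theorem \ref{mainthm:powers}]
By the first hypothesis, the de Rham Betti numbers of the closed fibers of $f$ equal those of its generic fiber. As $\fS$ is reduced, the cohomology sheaves of the perfect complex $Rf_* \Omega^\bullet_{\fX/\fS}$ are locally free and commute with base change. Let $\mH$ be their direct sum, of rank $b$. By Poincar\'e duality $(\det \mH)^{2}$ is trivial.

By \eqref{eq:BMS}, applied to the fiber over an $\mO_K$-point of $\fS$, the mod $p$ cohomology of a complex fiber has dimension $b$. The Leray spectral sequence over the finite complex $S(\C)$ then gives $\beta_{\ett}(\fX^n) = O(b^n)$. The upper bound for $\beta_{\dR}(\fX^n)$ is part of Proposition \ref{prop:comparison}.

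For the lower bound, consider the Griffiths line bundle $\lambda = \bigotimes_{j \ge 1} \det \mathrm{Fil}^j \mH_\C$ attached to the Hodge filtration. Its Hodge metric has semipositive curvature, which is positive wherever the period map is immersive \cite[\S 7]{Griffiths}. So $\lambda$ is nef and big, and Lemma \ref{lemma:lower} applies to $\mH_\C$.

Let $A$ be an ample line bundle on $\fS$. Let $E$ be the complex of Lemma \ref{lemma:representative} for the special fiber of $f$, and let $m$ be given by Lemma \ref{lemma:decalage} for $E$ and $A_k$. By that lemma, semicontinuity, and Lemma \ref{lemma:lower}, there is $c' > 0$ such that for large $n$
$$h^*(\fS_k, E^{\otimes n}) \ge h^0(\fS_k, \mH^{\otimes n} \otimes A^{-m}) \ge h^0(S_\C, \mH^{\otimes n} \otimes A^{-m}) \ge c'\, n^{d/2} b^n.$$
Proposition \ref{prop:comparison} now shows that $\beta_{\dR}(\fX^n) \asymp n^{d/2} b^n$. The assertion on $t(\fX^n)$ follows from \eqref{eq:UCT}, because the rational cohomology of $X^n(\C)$ has dimension $O(b^n)$.
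\end{proof}


\begin{thebibliography}{BBD82}

\bibitem[Ati69]{Atiyah} M.~F. Atiyah, \emph{The signature of fibre-bundles}, in: Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969.

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Ber02]{Berthelot} P.~Berthelot, \emph{Introduction \`a la th\'eorie arithm\'etique des $\mathcal{D}$-modules}, Ast\'erisque 279 (2002).

\bibitem[BMR08]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Cat03]{Catanese} F.~Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), special issue.

\bibitem[Del71]{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

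\bibitem[FM87]{FM} J.-M. Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. 67 (1987).

\bibitem[GL25]{GL} O.~Gabber and S.~Li, \emph{Bounding crystalline torsion from \'etale torsion}, arXiv:2506.13543.

\bibitem[GLL15]{GLL} O.~Gabber, Q.~Liu and D.~Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015).

\bibitem[Gri70]{Griffiths} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970).

\bibitem[Hil00]{Hillman} J.~A. Hillman, \emph{Complex surfaces which are fibre bundles}, Topology Appl. 100 (2000).

\bibitem[Kat70]{Katz} N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).

\bibitem[Kod67]{Kodaira} K.~Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967).

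\bibitem[Kot99]{Kotschick} D.~Kotschick, \emph{On regularly fibered complex surfaces}, Geom. Topol. Monogr. 2 (1999).

\bibitem[Kup02]{Kuperberg} G.~Kuperberg, \emph{Random words, quantum statistics, central limits, random matrices}, Methods Appl. Anal. 9 (2002).

\bibitem[LL23]{LL} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, Compos. Math. 159 (2023).

\bibitem[MB85]{MB} L.~Moret-Bailly, \emph{Un th\'eor\`eme de puret\'e pour les familles de courbes lisses}, C. R. Acad. Sci. Paris 300 (1985).

\bibitem[Nag18]{Nagamachi} I.~Nagamachi, \emph{Criteria for good reduction of hyperbolic polycurves}, arXiv:1801.08728.

\bibitem[Pet23]{Petrov} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, preprint, 2023.

\bibitem[Py25]{Py} P.~Py, \emph{Lectures on K\"ahler groups}, Princeton Univ. Press, 2025.

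\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Siu87]{Siu} Y.-T. Siu, \emph{Strong rigidity for K\"ahler manifolds and the construction of bounded holomorphic functions}, in: Discrete Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[Tam97]{Tamagawa} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. 109 (1997).

\bibitem[Yao19]{Yao} Z.~Yao, \emph{The crystalline comparison of $\mathrm{A}_{\mathrm{inf}}$-cohomology: the case of good reduction}, preprint, 2019.

\end{thebibliography}

\end{document}
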